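\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\mc}{\mathcal}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Bx}{Box}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator*{\Avg}{Avg}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Problem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{Integer Zeros of Resultants and Chow Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the $k$-tuples of integer forms of bounded height that have a common zero on a fixed projective variety of dimension less than $k$. We obtain an asymptotic formula with the best possible error exponent when all degrees are at least two, and also for linear forms if the variety contains no rational $(k-1)$-plane. Almost every such tuple has a single common zero, which is rational. This extends Katznelson's count of singular matrices to multivariate resultants, Chow forms and hyperdeterminants of boundary format. We then prove the Batyrev--Manin conjecture, with an asymptotic formula, for the Chow hypersurface of every nonlinear variety of codimension at least two in its Pl\"ucker embedding.
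\end{abstract}

\maketitle

\section{Introduction}
A system of more than $n$ equations on an $n$-dimensional projective variety usually has no solution. Among the systems with integer coefficients of bounded size a few are solvable nonetheless, and this paper determines how many there are and what their solutions look like.

In the last section we apply the same estimates to count the rational linear spaces of bounded height that meet a given variety.

\subsection{Problem statement}
Let $X\subset\PP^r$ be a nonempty closed subvariety defined over $\QQ$. It may be singular or reducible. Fix $k>\dim X$ and degrees $d_1,\dots,d_k$, and let $N=\sum_i\binom{r+d_i}{r}$.

\begin{Pro}\label{PA}
Let $\mc N(H)$ be the number of tuples $(F_1,\dots,F_k)$ of forms of degrees $d_1,\dots,d_k$, with integer coefficients in $[-H,H]$, that have a common zero in $X(\overline\QQ)$. How does $\mc N(H)$ grow?
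\end{Pro}

For $k=\dim X+1$ this asks for the number of integer zeros of a resultant. The tuples vanishing at one fixed rational point form a lattice of rank $N-k$, which suggests an answer.

\begin{Pro}\label{PB}
Is $\mc N(H)=(\mathfrak c+o(1))H^{N-k}$, where $\mathfrak c$ is the sum of the contributions of the individual rational points of $X$?
\end{Pro}

Some hypothesis is needed. If $X=\PP^{k-1}$ with $k\ge2$ and the forms are linear, we are counting singular matrices, and $\mc N(H)$ has order $H^{N-k}\log H$ \cite{Ka93}. If $X=\PP^1$ and $(d_1,d_2)=(1,2)$, then about $8H^{N-k}$ pairs have $F_1=0$, and almost all of those have only irrational common zeros.

\subsection{Results and applications}
Both examples involve linear forms on a linear space. We represent $P\in\PP^r(\QQ)$ by a primitive integer vector, and write $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the Euclidean norm. Let $\nu_d(P)$ be the vector of all degree $d$ monomials in $P$, and put
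\[
\omega_d(P)=\frac{\vol\{F\in\mathbb R[x_0,\dots,x_r]_d:\ |F|\le1,\ F(P)=0\}}{\|\nu_d(P)\|}\asymp|P|^{-d},
\]
where the volume is taken in the hyperplane $F(P)=0$.

\begin{Thm}\label{main}
Let $k>\dim X$, and suppose that either
\begin{enumerate}
\item[(a)] every $d_i$ is at least $2$, or
\item[(b)] every $d_i$ equals $1$, and $X$ contains no $(k-1)$-plane defined over $\QQ$.
\end{enumerate}
Then, for every $\eps>0$,
\[
\mc N(H)=\mathfrak c\,H^{N-k}+O(H^{N-k-1+\eps}),\qquad
\mathfrak c=\sum_{P\in X(\QQ)}\prod_{i=1}^k\omega_{d_i}(P)<\infty .
\]
All but $O(H^{N-k-1+\eps})$ of the tuples counted have exactly one common zero on $X$, and it is a rational point $P$ with $|P|\le H$.
\end{Thm}

If $X(\QQ)\ne\emptyset$, the exponent $N-k-1$ cannot be lowered, because $\mc N(H)$ is constant between consecutive integers. We do not treat systems that mix linear and nonlinear forms.

Along the way we bound the probability that the common zeros span a space of any given dimension.

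\begin{Thm}\label{span}
Let $\dim X\le n<k$ and $b\ge1$. Choose linear forms $l_1,\dots,l_k$ independently and uniformly with integer coefficients in $[-H,H]$. The probability that $X\cap V(l_1,\dots,l_k)$ spans a $(b-1)$-plane is
\[
O\bigl(H^{-\max(k,\,n+b)\min(k-n,\,b)}\bigr),
\]
with an additional factor $\log H$ when $k=n+b$.
\end{Thm}

This exponent is also best possible. Take $X\subset\PP^{n+b-1}$ geometrically irreducible and nondegenerate of dimension $n$, so that a general $(b-1)$-plane is spanned by its intersection with $X$. If $k\ge n+b$, use the tuples cutting out one fixed such plane. If $k<n+b$, use the tuples with $l_{n+1}=\dots=l_k=0$.

\subsubsection{Resultants and hyperdeterminants}
Taking $X$ to be a projective space or a Segre variety in Theorem \ref{main} gives the following. In the second case we use that a hyperdeterminant of boundary format is the resultant of a system of multilinear forms \cite[Chapter 14, Theorem 3.1]{GKZ}.

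\begin{Cor}
In each of the following cases, the polynomial in $N$ variables has $\mathfrak cH^{N-k}+O(H^{N-k-1+\eps})$ integer zeros in $[-H,H]^N$, with $\mathfrak c>0$:
\begin{enumerate}
\item the resultant of $k$ forms in $k\ge2$ variables, of any degrees $d_i\ge2$;
\item the hyperdeterminant of format $k\times k_1\times\dots\times k_m$, where $m\ge2$, $k_i\ge2$ and $k=1+\sum(k_i-1)$.
\end{enumerate}
\end{Cor}

\subsubsection{Linear spaces meeting a variety}
For a rational linear space $L\subset\PP^r$, let $\hgt(L)$ be the Euclidean norm of its primitive Pl\"ucker vector. Schmidt \cite{Sch} showed that the number of $L$ of codimension $k$ with $\hgt(L)\le B$ is asymptotic to $a(r+1,k)B^{r+1}$, for an explicit constant $a(r+1,k)>0$. When $\dim X=k-1$, those that meet $X$ form the \emph{Chow hypersurface} of $X$.

\begin{Thm}\label{chow}
Let $2\le k\le r-1$. Let $X\subset\PP^r$ be irreducible over $\QQ$, of dimension less than $k$, and not a $(k-1)$-plane. Call a rational linear space $L$ of codimension $k$ \emph{admissible} if it meets $X(\overline\QQ)$ and, in case $\dim X=k-1$, no hyperplane contains $L\cup X$. There is $\eta=\eta(r,k)>0$ such that
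\[
\#\{L\text{ admissible}:\ \hgt(L)\le B\}=a(r,k)\Bigl(\sum_{P\in X(\QQ)}\|P\|^{-k}\Bigr)B^r+O(B^{r-\eta}).
\]
\end{Thm}

The hyperplane condition is vacuous if $X$ is nondegenerate. Otherwise it removes a proper closed subset of the Chow hypersurface.

For geometrically irreducible $X$, the variety of all $L$ meeting $X$ is birational to a Grassmann bundle $Y$ over a resolution $\widetilde X$ of $X$. If $\mc L$ is the Pl\"ucker class and $h$ the hyperplane class, then $K_Y+r\mc L$ is the pullback of the effective class $K_{\widetilde X}+kh$. The conjecture of Batyrev and Manin \cite{BM} therefore predicts $O(B^{r+\eps})$ points on a dense open subset. Its refinement by Batyrev and Tschinkel \cite{BT} predicts a leading constant that is a sum over the rational fibers. Theorem \ref{chow} confirms both predictions, whatever the degree and the singularities of $X$.

\subsection{Previous work}
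When $X$ and the forms are linear, Problem \ref{PA} concerns integer matrices of given rank, and was solved for the Euclidean norm by Katznelson \cite{Ka93,Ka94}. The analogue of Theorem \ref{chow} for linear $X$ concerns Schubert varieties, which were studied by Thunder \cite{Th08}. For binary forms a common zero gives a common factor over $\ZZ$, and the count is elementary. In these cases a solvable system comes with a rational kernel or a rational factor that can be summed over directly.

In general the common zeros may be irrational. A rational zero may also be so large that the lattice of forms vanishing at it is not spanned by forms of height $H$. For $k=\dim X+1$ the best general bound we know of is $\mc N(H)\ll H^{N-2+\eps}$, which follows by applying Salberger's dimension growth theorem \cite{Sal} to the resultant hypersurface. We have not found the order of magnitude of $\mc N(H)$ in the literature even for three ternary quadratic forms.

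Several of our tools come from earlier work. Sums of lattice point counts over rational points appear in \cite{Ka93,PV,BLS}. Counting the vectors modulo a large prime on which a random linear form is concentrated is a standard method for random matrices; see \cite{FJLS}. In Section \ref{SS} we use a technique of Tseng \cite{Ts}, who bounded the dimension of the locus of improperly intersecting hypersurfaces by sorting the excess components by their linear span and imposing the equations one at a time inside that span.

\subsection{Proof idea}
We reduce modulo a prime $p$ whose size is a power of $H$. This leaves finitely many possible zeros, so a union bound becomes available. A random linear form vanishes on a $b$-dimensional subspace $\Lambda\subset\FF_p^{r+1}$ with probability $O(p^{-b})$, unless $\Lambda$ contains reductions of short nonzero integer vectors. Those vectors span a rational subspace of small height, and Schmidt's theorem limits the number of such subspaces.

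Applied in $\QQ^{r+1}$ this count is too weak, since it ignores $X$. We therefore project first. If $\Lambda$ is spanned by points of $X$, it is determined up to boundedly many choices by a suitable projection to a space of dimension $\dim X+b$. This proves Theorem \ref{span}, and disposes of irrational zeros without reference to their fields of definition.

For a rational zero of large height we project to one more dimension, so that the image of $X$ satisfies a nontrivial equation $G=0$. An integer vector with $G\ne0$ satisfies $G\equiv0\pmod p$ for very few $p$, and averaging over $p$ gives the saving we need.

\section{Example}
We outline the argument for three ternary quadratic forms. This section is informal, ignores logarithms, and is not used later. We regard the forms as three linear forms on the Veronese surface $V\subset\PP^5$. A rational zero $P\in\PP^2$ with $|P|\le H$ occurs with probability about $H^{-3}|P|^{-6}$, and these points give the main term. Everything else should have probability at most $H^{-4}$.

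\subsection{Case of two conjugate zeros}
The three linear forms vanish on a rational secant line of $V$. Take $p\approx H^2$. There are about $p^4$ secant lines modulo $p$, and projection matches them with the lines of $\PP^3$ up to bounded multiplicity. The forms vanish on a typical line with probability $p^{-6}$, for a total of $p^{-2}=H^{-4}$.

One kind of atypical line passes through the reduction of a point of $\PP^3(\QQ)$ of height about $Y\le p/H$. There are about $p^2Y^4$ such lines, each with probability $(pHY)^{-3}$. The total is $Y/(pH^3)\le H^{-4}$.

\subsection{Case of a large rational zero}
Take $p\approx H^4$ and project $V$ to a quartic surface $G=0$ in $\PP^3$. The $p^2$ typical points contribute $p^2p^{-3}=H^{-4}$.

One kind of atypical point maps to the reduction of some $Q\in\PP^3(\QQ)$ of height about $Y\le p/H$, and has probability $(HY)^{-3}$. There are about $Y^4$ points $Q$. If $G(Q)\ne0$, then $Q$ lies on the quartic modulo $p$ for a proportion of only about $1/p$ of the primes. On average these points contribute $Y/(pH^3)\le H^{-4}$. By using several projections we can arrange that $G(Q)\ne0$, unless the point is the reduction of a rational point of $V$.

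\section{General Argument}
We use the following conventions.
\begin{enumerate}
\item Implied constants may depend on $X$, $r$, $k$, the degrees and $\eps$, but not on $H$, $B$, $R$ or $p$. We take $H$, $B$ and $R$ sufficiently large.
\item Irreducible components are geometric unless stated otherwise. The degree of a closed set is the sum of the degrees of its components. B\'ezout's inequality $\deg(Y\cap V(F))\le\deg Y\deg F$ then bounds the number of components of every intersection below.
\item $X_p$ is the fiber at $p$ of the closure of $X$ in $\PP^r_\ZZ$. For large $p$ it has the same dimension as $X$ and bounded degree.
\end{enumerate}

\begin{center}
\begin{tabular}{l|p{11.5cm}}
Symbol & Meaning\\\hline
$\Bx(d,H)$ & integer forms of degree $d$ with $|F|\le H$, with the uniform probability measure\\
$\hgt(U)$ & covolume of $U\cap\ZZ^m$ for a subspace $U\subset\QQ^m$; $\hgt(0)=1$\\
$U_p$ & image of $U\cap\ZZ^m$ in $\FF_p^m$, of the same dimension as $U$\\
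$\Avg_{p\sim R}$ & average over the primes $p\in[R,2R]$\\
$S_H(\Lambda)$, $\sigma_H(\Lambda)$ & short vectors and weight of $\Lambda$ (Definition \ref{short})\\
$\mc S(Y,b,s)$ & subspaces spanned by their intersection with $Y$ (Definition \ref{spanD})
\end{tabular}
\end{center}

\subsection{Counting subspaces and points}
By \cite{Sch}, there are $O(Y^m)$ subspaces $U\subset\QQ^m$ with $\hgt(U)\le Y$, and there are none if $Y<1$. Dyadic summation gives, for $j\ge1$ and $Y>0$,
\begin{equation}\label{schmidt}
\sum_{\hgt(U)\le Y}\Bigl(\frac{Y}{\hgt(U)}\Bigr)^j\ll
\begin{cases}Y^{\max(j,m)}&\text{if }j\ne m,\\ Y^m\log(2+Y)&\text{if }j=m.\end{cases}
\end{equation}

A projective variety of dimension $n$ has $O(T^{n+1})$ rational points with $|P|\le T$. If it is integral over $\QQ$ and of degree at least $2$, it has $O(T^{n+\eps})$ such points \cite{Sal}.

\begin{Lem}\label{points}
Put $d=2$ in case (a) of Theorem \ref{main} and $d=1$ in case (b). For $T\ge1$,
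\[
\sum_{P\in X(\QQ),\,|P|>T}|P|^{-dk}\ll T^{-1+\eps},\qquad
\sum_{P\in X(\QQ),\,|P|\le T}|P|^{1-dk}\ll T^\eps .
\]
\end{Lem}

\begin{proof}
It suffices to show that there are $O(T^{dk-1+\eps})$ points with $|P|\le T$. In case (a) there are $O(T^k)$. In case (b) every $\QQ$-irreducible component has dimension at most $k-2$ or degree at least $2$, so there are $O(T^{k-1+\eps})$.
\end{proof}

\subsection{Reduction modulo primes}
\begin{Lem}\label{transfer}
Fix a constructible set $\mc C\subset\Aff^m_\ZZ$ and $A\ge1$, and let $R\ge H$. If $x\in\ZZ^m$ satisfies $|x|\le H^A$ and lies in $\mc C$ as a $\QQ$-point, then $x\bmod p$ lies in $\mc C$ for at least half of the primes $p\in[R,2R]$.
\end{Lem}

\begin{proof}
Write $\mc C$ as a finite union of sets $\{g_1=\dots=g_u=0,\ g\ne0\}$, and choose one that contains $x$. It contains $x\bmod p$ unless $p\mid g(x)$. The nonzero integer $g(x)$ has size $H^{O(1)}$, so it has $O(1)$ prime factors that are at least $H$.
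\end{proof}

\begin{Lem}\label{small}
If the forms $F_i\in\Bx(d_i,H)$ have a common zero on $X$, then they have one with a coordinate equal to $1$, all of whose coordinates are roots of nonzero integer polynomials of degree $O(1)$ with coefficients of size $H^{O(1)}$.
\end{Lem}

\begin{proof}
Let $\mc Z\subset\Aff^N_\QQ\times X$ be the universal zero set, and let $W$ be a $\QQ$-irreducible closed subset of its image in $\Aff^N_\QQ$. Choose a closed point in the fiber over the generic point of $W$, and a standard affine chart containing it. Over a dense principal open set $W^\circ\subset W$, this point spreads out to a subscheme of $\mc Z$ that lies in the chart and is finite and surjective over $W^\circ$. On it, each coordinate satisfies a monic polynomial with coefficients regular on $W^\circ$. Evaluating these coefficients proves the lemma for tuples in $W^\circ$. Noetherian induction finishes the proof.
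\end{proof}

\subsection{Short vectors}
\begin{Def}\label{short}
For a subspace $\Lambda\subset\FF_p^{r+1}$, let
\[
S_H(\Lambda)=\Bigl\{u\in\ZZ^{r+1}:\ |u|<\frac{p}{2(r+1)H},\ u\bmod p\in\Lambda\Bigr\},\qquad
\sigma_H(\Lambda)=\frac{\#S_H(\Lambda)}{p^{\dim\Lambda}}.
\]
We omit $H$ when it is clear. We regard a point of $\PP^r(\FF_p)$ as a one-dimensional subspace.
\end{Def}

Note that $\sigma_H(\Lambda)$ is nonincreasing in $H$. We also use this definition and the results about it in the target $\PP^{r'}$ of the Veronese map $\nu_2$.

\begin{Lem}\label{poisson}
Let $\Lambda\subset\FF_p^{r+1}$ be a subspace.
\begin{enumerate}
\item The number of $l\in\Bx(1,2H)$ vanishing on $\Lambda$ is $O(H^{r+1}\sigma_H(\Lambda))$.
\item If $l\in\Bx(1,H)$ vanishes on $\Lambda$, then $l(u)=0$ in $\ZZ$ for all $u\in S_H(\Lambda)$.
\end{enumerate}
\end{Lem}

\begin{proof}
The integer forms vanishing on $\Lambda$ make up a lattice $\Gamma$ of covolume $p^{\dim\Lambda}$, whose dual is $\{u/p: u\in\ZZ^{r+1},\ u\bmod p\in\Lambda\}$. Fix a Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-2,2]^{r+1}$ and with $\widehat\phi$ supported in $|\xi|<1/(2r+2)$. Poisson summation gives
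\[
\sum_{l\in\Gamma}\phi(l/H)=\frac{H^{r+1}}{p^{\dim\Lambda}}\sum_{u\in S(\Lambda)}\widehat\phi(Hu/p),
\]
which proves (1). In (2), the integer $l(u)$ is divisible by $p$ and $|l(u)|<p$.
\end{proof}

\begin{Lem}\label{higher}
Let $e\ge2$ be fixed and $p$ large. Let $\Lambda\subset\FF_p^{r'+1}$ be a subspace and $Z\subset\PP^r(\overline\FF_p)$ a set such that $\nu_2(Z)$ spans $\PP(\Lambda)$. Then a random $F\in\Bx(e,H)$ vanishes on $Z$ with probability $O(\sigma_H(\Lambda))$.
\end{Lem}

\begin{proof}
We may shrink $Z$ to $b=\dim\Lambda$ points. A nonzero polynomial of degree $b<p$ cannot vanish on $\{0,\dots,b\}^{r+1}$. So there is a linear form $g$ with coefficients in $\{0,\dots,b\}$ that vanishes nowhere on $Z$.

Let $\mc A$ be the set of $F\in\Bx(e,H)$ vanishing on $Z$, and consider
\[
\mc A\times\Bx(2,H)\to\Bx(e,O(H)),\qquad(F,Q)\mapsto F+g^{e-2}Q .
\]
If two pairs have the same image, the difference of their quadrics vanishes on $Z$. As a linear form on $\PP^{r'}$, it vanishes on $\Lambda$. By Lemma \ref{poisson}, each fiber has size $O(\#\Bx(2,H)\,\sigma(\Lambda))$. Hence $\#\mc A\ll\#\Bx(e,H)\,\sigma(\Lambda)$.
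\end{proof}

The next lemma lets us count short vectors after a projection.

\begin{Lem}\label{project}
Fix a linear map $\pi:\ZZ^{r+1}\to\ZZ^m$, and suppose that $\pi\bmod p$ is injective on $\Lambda$. Let $U\subset\QQ^m$ be the span of $\pi(S_H(\Lambda))$, and put $c=\dim U$ and $a=\dim(\pi\Lambda\cap U_p)$. Then
\[
\hgt(U)\cdot\#S_H(\Lambda)\ll_\pi p^a/H^c .
\]
\end{Lem}

\begin{proof}
Two elements of $S(\Lambda)$ with the same image are congruent modulo $p$, and so are equal. Thus $\pi$ embeds $S(\Lambda)$ in the lattice
\[
\Gamma=\{v\in U\cap\ZZ^m:\ v\bmod p\in\pi\Lambda\},
\]
which has rank $c$ and covolume $\hgt(U)p^{c-a}$. The image consists of vectors of norm $O(p/H)$ and spans $U$, so all successive minima of $\Gamma$ are $O(p/H)$. By Minkowski's second theorem, $\Gamma$ has $O((p/H)^c/\det\Gamma)$ vectors of norm $O(p/H)$.
\end{proof}

\section{Zeros with a Given Span}\label{SS}
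\begin{Def}\label{spanD}
For a closed set $Y\subset\PP^r$ over $\overline\FF_p$, let $\mc S(Y,b,s)$ be the set of $b$-dimensional subspaces $\Lambda\subset\FF_p^{r+1}$ such that $\PP(\Lambda)$ is spanned by the components of $Y\cap\PP(\Lambda)$ of dimension at least $s$.
\end{Def}

In the next two statements $Y$ has dimension at most $n$ and degree at most $D<p$. We let $0\le s\le n$ and $b\ge1$, and put $t=n-s$.

\begin{Lem}\label{recover}
For every $\Lambda\in\mc S(Y,b,s)$ there is a map $\pi:\ZZ^{r+1}\to\ZZ^{t+b}$, with entries in $\{0,\dots,D\}$, such that $\pi\bmod p$ is injective on $\Lambda$ and $\PP(\Lambda)$ is spanned by some of the components of $Y\cap\PP(\pi^{-1}\pi\Lambda)$.
\end{Lem}

\begin{proof}
For the first $b$ rows of $\pi$, take coordinates that restrict to a basis of $\Lambda^*$. Let $\rho$ be the linear projection onto $\Lambda$ that preserves these coordinates. If the remaining rows are $l_1,\dots,l_t$, then $\pi^{-1}\pi\Lambda$ is cut out by the forms $l_i'(v)=l_i(v-\rho v)$.

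We choose the $l_i$ in turn. The set $Y\cap V(l_1',\dots,l_{i-1}')$ has at most $D$ components. On each one not contained in $\PP(\Lambda)$, pick a point $v$ with $v\ne\rho v$. As in Lemma \ref{higher}, there is an $l_i$ with coefficients in $\{0,\dots,D\}$ such that $l_i'(v)\ne0$ for all these $v$. By induction, every component of $Y'=Y\cap V(l_1',\dots,l_t')$ that is not contained in $\PP(\Lambda)$ has dimension at most $n-t=s$.

Now let $Z$ be a component of $Y\cap\PP(\Lambda)$ of dimension at least $s$. A component of $Y'$ strictly containing $Z$ would have dimension greater than $s$ and would not lie in $\PP(\Lambda)$. There is none, so $Z$ is a component of $Y'$.
\end{proof}

\begin{Prop}\label{moment}
Let $j>t$ and $K=\max(j,t+b)$, and suppose $H^{K/b}\le p\le2H^{K/b}$. Then
\[
\sum_{\Lambda\in\mc S(Y,b,s)}\sigma_H(\Lambda)^j\ll H^{-K\min(j-t,\,b)},
\]
with an additional factor $\log H$ when $j=t+b$. The constant depends only on $r$, $n$, $j$ and $D$.
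\end{Prop}

\begin{proof}
Assign to each $\Lambda$ a map $\pi$ as in Lemma \ref{recover}. There are $O(1)$ maps, so we may fix $\pi$. By B\'ezout's inequality, $\pi\Lambda$ then determines $\Lambda$ up to $2^D$ choices.

Put $m=t+b$, and attach $U$, $c$ and $a$ to $\Lambda$ as in Lemma \ref{project}. We may fix $a$ and $c$, and we have $a\le\min(b,c)$. Given $U$, there are $O(p^{a(c-a)})$ choices for $\pi\Lambda\cap U_p$, and then $O(p^{(b-a)t})$ choices for $\pi\Lambda\subset\FF_p^m$. By Lemma \ref{project},
\[
\hgt(U)\ll\frac{p^a}{H^c},\qquad \sigma(\Lambda)\ll p^{-b}\,\frac{p^a/H^c}{\hgt(U)} .
\]
Summing over $U$ with \eqref{schmidt} and using $H^K\asymp p^b$, we obtain a contribution
\[
\ll p^{-bj}\,p^{a(c-a)+(b-a)t}\,(p^a/H^c)^K\asymp p^{E-bj},
\]
times $\log H$ if $j=m$, where
\begin{align*}
E&=a(c-a)+(b-a)t+aK-bc\\
&=bt+a(K-m)-(b-a)(c-a)\ \le\ bt+b(K-m)=b(K-b).
\end{align*}
Thus $p^{E-bj}\ll H^{-K(j+b-K)}$, and $j+b-K=\min(j-t,b)$.
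\end{proof}

\subsection{Linear forms}
We prove Theorem \ref{span} in a form that allows unequal heights.

\begin{Prop}\label{linear}
Fix $A\ge1$, and let $H\le H_i\le H^A$. The bound of Theorem \ref{span} holds for independent random forms $l_i\in\Bx(1,H_i)$. In particular, they have more than one common zero on $X$ with probability $O(H^{-k-1})$.
\end{Prop}

\begin{proof}
By Chevalley's theorem, having at least $b$ linearly independent common zeros on the closure of $X$ in $\PP^r_\ZZ$ is a constructible condition on $(l_1,\dots,l_k)$ over $\ZZ$. So is the condition that the common zeros span exactly a $(b-1)$-plane. Put $K=\max(k,n+b)$ and $R=H^{K/b}\ge H$. By Lemma \ref{transfer}, the probability in question is at most twice the average over $p\sim R$ of the same probability modulo $p$.

Modulo $p$ the span of the common zeros is Galois stable, so it is $\PP(\Lambda)$ for some $\Lambda\in\mc S(X_p,b,0)$. Every $l_i$ vanishes on $\Lambda$. For fixed $\Lambda$ this has probability $O(\prod_i\sigma_{H_i}(\Lambda))=O(\sigma_H(\Lambda)^k)$, by Lemma \ref{poisson}. Now apply Proposition \ref{moment} with $s=0$ and $j=k$.

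For the last assertion take $n=k-1$ and sum the bounds $O(H^{-(k-1+b)})$ over $2\le b\le r+1$.
\end{proof}

\subsection{Forms of higher degree}
A form of high degree need not vanish on the whole span of the common zeros. We therefore impose the forms one at a time inside the span, as in \cite{Ts}.

\begin{Prop}\label{irrational}
Suppose every $d_i\ge2$. The probability that independent random forms $F_i\in\Bx(d_i,H)$ have a common zero on $X$, but no rational one, is $O(H^{-k-1})$.
\end{Prop}

\begin{proof}
Let $F=(F_1,\dots,F_k)$ be such a tuple, and let $x$ be a zero given by Lemma \ref{small}. The Galois conjugates of $\nu_2(x)$ span a rational subspace $\Lambda$, of dimension $b\ge2$ since $x$ is irrational. It is spanned by the vectors $\mathrm{Tr}_{\QQ(x)/\QQ}(\alpha\,\nu_2(x))$, where $\alpha$ runs over the monomials of bounded degree in the coordinates of $x$. Hence $\Lambda$ has a basis $w=(w_1,\dots,w_b)$ of integer vectors of size $H^{O(1)}$.

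For $0\le i\le k$, put
\[
T_i=\{y\in X:\ \nu_2(y)\in\PP(\Lambda),\ F_1(y)=\dots=F_i(y)=0\},
\]
and let $s_i$ be the local dimension of $T_i$ at $x$. It is the same at every conjugate of $x$, and $k-1\ge s_0\ge\dots\ge s_k\ge0$. Write $s=s_0$. Then
\begin{equation}\label{bs}
b\ge s+2 .
\end{equation}
This is clear if $s=0$. If $s\ge1$, then $\nu_2(T_0)$ is a proper closed subset of $\PP(\Lambda)$, because a Veronese variety of degree two contains no line. So $s<b-1$.

There are $O(1)$ possibilities for $(b,s_0,\dots,s_k)$, and we fix one. Consider the following condition on $(F,w)$: the $w_\mu$ are independent, and there are $x_1,\dots,x_b\in T_k$ such that the $\nu_2(x_\mu)$ are independent and $\dim_{x_\mu}T_i=s_i$ for all $i$ and $\mu$. It is constructible over $\ZZ$, by semicontinuity of fiber dimension \cite[13.1.3]{EGA} and Chevalley's theorem. Put
\[
t=k-1-s,\qquad K=t+b,\qquad R=H^{K/b}.
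\]
By Lemma \ref{transfer}, it suffices to bound, for each prime $p\in[R,2R]$, the probability that the condition holds modulo $p$ for some subspace $\Lambda\subset\FF_p^{r'+1}$.

Such a $\Lambda$ belongs to $\mc S(\nu_2(X_p),b,s)$. Fix it, and fix $k-s$ indices $i$ with $s_i=s_{i-1}$. For such an $i$, a component of $T_i$ of dimension $s_i$ through $x_\mu$ is also a component of $T_{i-1}$. So $F_i$ vanishes on a union of components of $T_{i-1}$ whose image under $\nu_2$ spans $\PP(\Lambda)$. Given $F_1,\dots,F_{i-1}$, there are $O(1)$ such unions. By Lemma \ref{higher}, the conditional probability that $F_i$ vanishes on one of them is $O(\sigma(\Lambda))$.

The probability for a fixed $\Lambda$ is therefore $O(\sigma(\Lambda)^{k-s})$. We sum over $\Lambda$ using Proposition \ref{moment}, with $n=k-1$ and $j=k-s=t+1<t+b$. The result is $O(H^{-(t+b)})$, and $t+b\ge k+1$ by \eqref{bs}.
\end{proof}

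\section{Rational Zeros}
\subsection{Averaging over primes}
In this subsection $X$ is any variety over $\QQ$ of dimension less than $k$.

\begin{Def}
For $P\in X_p(\FF_p)$, let $U(P)\subset\QQ^{r+1}$ be the span of $S_H(P)$. We say that $P$ has \emph{type $c$} if $\PP(U(P))\subset X$ and $\dim U(P)=c$. This includes $c=0$. If $\PP(U(P))\not\subset X$, we call $P$ \emph{external}.
\end{Def}

\begin{Prop}\label{types}
If $R\le H^{k+1}$, then
\[
\Avg_{p\sim R}\sum_{P\text{ of type }c}\sigma_H(P)^k\ll\frac{\log R}{R}\Bigl(\frac R{H^k}\Bigr)^c,\qquad
\Avg_{p\sim R}\sum_{P\text{ external}}\sigma_H(P)^k\ll\frac{\log R}{R}.
\]
\end{Prop}

\begin{proof}
A point of type $0$ has $\sigma(P)=1/p$, and $\#X_p(\FF_p)\ll p^{k-1}$. This settles $c=0$. For every other point, $S(P)$ contains a nonzero vector, and its reduction generates $P$.

Suppose $\pi:\ZZ^{r+1}\to\ZZ^m$ is a fixed map whose rows have no common zero on $X$. The same is then true on $X_p$ for large $p$. The fibers of $X_p\to\PP^{m-1}$ are finite linear sections, so they have $O(1)$ points. Put $U=\pi U(P)$. Since $\pi P\subset U_p$, Lemma \ref{project} applies with $a=1$ and gives
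\begin{equation}\label{one}
\sigma(P)\ll\frac1{H^{\dim U}\hgt(U)},\qquad\hgt(U)\ll\frac R{H^{\dim U}} .
\end{equation}

\emph{Points of type $c\ge1$.} As $\dim X<k$, we can choose such a $\pi$ with $m=k$. It is injective on $U(P)$, because $\PP(U(P))\subset X$. So $\dim U=c$. Each $U$ arises from $O(p^{c-1})$ points $P$. By \eqref{one} and \eqref{schmidt}, the sum is
\[
\ll R^{c-1}H^{-ck}\sum_{U\subset\QQ^k,\ \hgt(U)\ll R}\hgt(U)^{-k}\ll R^{c-1}H^{-ck}\log R .
\]

\emph{External points.} Let $y\in\PP^r(\overline\QQ)\setminus X$. The cone over $X$ with vertex $y$ has dimension at most $k$, so there is a map $\pi:\ZZ^{r+1}\to\ZZ^{k+1}$ whose rows have no common zero on it. Then $\pi(y)\notin\pi(X)$. Since $\pi(X)\subset\PP^k$ is closed and defined over $\QQ$, some integer form $G$ vanishes on $\pi(X)$ but not at $\pi(y)$. By Noetherianity, there is a finite set of such pairs $(\pi,G)$ for which $X$ is the common zero set of the forms $G\circ\pi$.

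If $P$ is external, then for one of these pairs $G$ does not vanish identically on $U=\pi U(P)$. Fix the pair and $c=\dim U\ge1$. We have $G(\pi P)=0$ in $\FF_p$, so each $U$ arises from $O(n_p(U))$ points $P$, where
\[
n_p(U)=\#\{Q\in\PP(U_p)(\FF_p):\ G(Q)=0\}.
\]
The lattice $U\cap\ZZ^{k+1}$ has a basis of vectors of norm $O(\hgt(U))=O(R)$. Some combination $v$ of these with bounded coefficients has $G(v)\ne0$. Only $O(1)$ primes in $[R,2R]$ divide $G(v)$, and for them we use $n_p(U)\ll R^{c-1}$. For the other primes $G$ is a nonzero form on $U_p$, so $n_p(U)\ll R^{c-2}$; when $c=1$ this holds because $n_p(U)=0$. Hence
\[
\Avg_{p\sim R}n_p(U)\ll R^{c-2}\log R .
\]
By \eqref{one} and \eqref{schmidt}, the average contribution is
\[
\ll\frac{R^{c-2}\log R}{H^{ck}}\sum_{U\subset\QQ^{k+1},\ \hgt(U)\ll R/H^c}\hgt(U)^{-k}
\ll\frac{\log R}R\Bigl(\frac R{H^{k+1}}\Bigr)^c\le\frac{\log R}R .\qedhere
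\]
\end{proof}

\subsection{Zeros of small height}
\begin{Lem}\label{lattice}
Fix $e\ge1$, and let $P\in\PP^r(\QQ)$ with $|P|\le H$. Then
\[
\#\{F\in\Bx(e,H):F(P)=0\}=\omega_e(P)\,H^{\binom{r+e}r-1}\bigl(1+O(|P|/H)\bigr).
\]
Uniformly in $y\in\PP^r(\overline\QQ)\setminus\{P\}$, the proportion of these forms with $F(y)=0$ is $O(|P|/H)$.
\end{Lem}

\begin{proof}
Since $\nu_e(P)$ is primitive, the lattice of integer forms vanishing at $P$ has covolume $\|\nu_e(P)\|$. It is spanned over $\QQ$ by the forms $x^\alpha(P_ix_j-P_jx_i)$, which have norm at most $|P|$. So it has a fundamental domain of diameter $O(|P|)$. The section of the cube $|F|\le1$ is convex and contains the unit ball of the hyperplane. Comparing with the volumes of its dilates by $H\pm O(|P|)$ gives the formula.

One of the spanning forms, say $F_0$, does not vanish at $y$. As $F$ runs over the forms in $\Bx(e,H)$ vanishing at $P$ and $y$, and $a$ over the integers in $[0,H/|P|]$, the forms $F+aF_0$ are distinct. They lie in $\Bx(e,2H)$ and vanish at $P$, so the second assertion follows from the first.
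\end{proof}

\subsection{Zeros of large height}
\begin{Prop}\label{tail}
Assume (a) or (b) of Theorem \ref{main}, and let $1\le T\le H$. The probability that independent random forms $F_i\in\Bx(d_i,H)$ have a common zero on $X$, but no rational one with $|P|\le T$, is $O(H^{-k+\eps}/T)$.
\end{Prop}

\begin{proof}
Let $d$ be as in Lemma \ref{points}. By Lemmas \ref{lattice} and \ref{points}, a rational zero with $T<|P|\le H$ exists with probability $O(H^{-k}T^{-1+\eps})$. So we may take $T=H$. By Propositions \ref{linear} and \ref{irrational}, we need only consider tuples $F$ that have a rational zero $P_F$ and, in case (b), no other zero on $X$.

Put $R=H^{k+1}$. Call a prime $p\in[R,2R]$ \emph{bad} for $F$ if all $F_i(P_0)\equiv0\pmod p$ for some $P_0\in X(\QQ)$ with $|P_0|\le H$. There are $O(H^k)$ such points $P_0$. For each of them some $F_i(P_0)$ is a nonzero integer of size $H^{O(1)}$. Hence $O(H^k)$ primes are bad, which is fewer than half of the primes in $[R,2R]$.

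Suppose $p$ is not bad. Let $P$ be the reduction of $\nu_d(P_F)$, and consider its type with respect to the variety $X'=\nu_d(X)$. It cannot have type $c\ge2$. In case (a), $X'$ contains no line. In case (b), Lemma \ref{poisson}(2) would make every point of $\PP(U(P))$ a common zero.

If $P$ has type $1$, then $U(P)$ is spanned by $\nu_d(P_0)$ for some $P_0\in X(\QQ)$, and $P$ is the reduction of $\nu_d(P_0)$. As $p$ is not bad, $|P_0|>H$. Lemma \ref{project}, with $\pi$ the identity, gives $\sigma(P)\ll H^{-1}|P_0|^{-d}$.

For a fixed point $x\in X_p(\FF_p)$, all the $F_i$ vanish at $x$ with probability $O(\sigma(\nu_d(x))^k)$, by Lemma \ref{poisson} or Lemma \ref{higher}. We sum over the points that are external, of type $0$, or of type $1$ with $|P_0|>H$, and average over $p$. By Proposition \ref{types} for $X'$ and Lemma \ref{points}, the probability is
\[
\ll\frac{\log R}R+H^{-k}\sum_{P_0\in X(\QQ),\,|P_0|>H}|P_0|^{-dk}\ll H^{-k-1+\eps}.\qedhere
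\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
We count the pairs $(F,P)$, where $F_i\in\Bx(d_i,H)$ and $P\in X(\QQ)$ is a common zero with $|P|\le H$. We have $\prod_i\omega_{d_i}(P)\ll|P|^{-dk}$. By Lemmas \ref{lattice} and \ref{points}, the series $\mathfrak c$ converges and the number of pairs is
\[
H^{N-k}\sum_{|P|\le H}\Bigl(1+O\Bigl(\frac{|P|}H\Bigr)\Bigr)\prod_{i=1}^k\omega_{d_i}(P)=\mathfrak cH^{N-k}+O(H^{N-k-1+\eps}).
\]

Suppose that in such a pair $F$ has a second zero on $X$. Since $\dim X<k$, some $F_i$ must vanish on a component of $X\cap V(F_1,\dots,F_{i-1})$ other than $\{P\}$. Given $F_1,\dots,F_{i-1}$, there are $O(1)$ such components, and we choose a point $y\ne P$ on each. By Lemma \ref{lattice}, a second zero occurs for a proportion $O(|P|/H)$ of the tuples vanishing at $P$. By Lemma \ref{points}, this accounts for $O(H^{N-k-1+\eps})$ pairs.

Hence $\mathfrak cH^{N-k}+O(H^{N-k-1+\eps})$ tuples have exactly one zero on $X$, this zero being rational with $|P|\le H$. By the previous paragraph and Proposition \ref{tail} with $T=H$, there are $O(H^{N-k-1+\eps})$ other solvable tuples.\qed

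\section{Application: Linear spaces meeting a variety}
We now prove Theorem \ref{chow}. The integer linear forms vanishing on $L$ make up a primitive lattice $E(L)\subset\ZZ^{r+1}$ of rank $k$ and covolume $\hgt(L)$. The new difficulty is that the successive minima of $E(L)$ may be very unequal. Put
\[
\theta=\frac1{4kr},\qquad T=B^\theta .
\]

\subsection{Spaces through a small point}
We use the following refinement, due to Kim, of results of Schmidt \cite{Sch} and Thunder \cite{Th93}. We state it only for integer lattices and with a weakened error term.

\begin{Thm}[{\cite[Theorems 1.3 and 1.5]{Kim}}]\label{kim}
Let $\Gamma\subset\ZZ^m$ be a lattice of rank $n>k$, and let $\Gamma_0\subset\Gamma$ be a primitive sublattice of rank at most $n-k$, possibly zero. For $B\ge1$, the number of primitive rank $k$ sublattices of $\Gamma$ that have covolume at most $B$ and meet $\Gamma_0$ trivially is
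\[
a(n,k)\frac{B^n}{(\det\Gamma)^k}+O_n(B^{n-1/n}).
\]
\end{Thm}

For $P\in X(\QQ)$, take $\Gamma$ to be the lattice of linear forms vanishing at $P$. It has rank $r$ and covolume $\|P\|$. If $\dim X<k-1$, take $\Gamma_0=0$. If $\dim X=k-1$, let $\Gamma_0$ consist of the forms vanishing on $X$. Its rank is at most $r-k$, since $X$ is not linear. So the number of admissible $L$ through $P$ with $\hgt(L)\le B$ is
\[
a(r,k)\|P\|^{-k}B^r+O(B^{r-1/r}).
\]
Similarly, $O(B^{r-1})$ of these spaces pass through two given rational points; if $k=r-1$ there is at most one.

There are $O(T^k)$ points $P\in X(\QQ)$ with $|P|\le T$. By inclusion and exclusion and Lemma \ref{points}, the number of admissible $L$ of height at most $B$ that contain such a point is
\begin{equation}\label{mainterm}
a(r,k)\Bigl(\sum_{P\in X(\QQ)}\|P\|^{-k}\Bigr)B^r+O\bigl(B^rT^{-1/2}+T^kB^{r-1/r}+T^{2k}B^{r-1}\bigr).
\end{equation}
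Each error term saves a power of $B$.

\subsection{The remaining spaces}
Call an admissible $L$ \emph{exceptional} if it contains no $P\in X(\QQ)$ with $|P|\le T$. In view of \eqref{mainterm}, the following proposition completes the proof of Theorem \ref{chow}.

\begin{Prop}
There are $O(B^{r-\eta})$ exceptional $L$ with $\hgt(L)\le B$, for some $\eta=\eta(r,k)>0$.
\end{Prop}

\begin{proof}
Let $e_1,\dots,e_k\in E(L)$ be independent vectors realizing the successive minima for the supremum norm. Let $H_i$ be the least power of $2$ with $H_i\ge k|e_i|$. Then $H_1\le\dots\le H_k$, and $B_0=\prod H_i\ll B$ by Minkowski's second theorem. There are $O((\log B)^k)$ possible sequences $(H_i)$, so we may fix one.

For any integers $1\le a_{ij}\le H_j/H_i$, the forms
\[
l_j=e_j+\sum_{i<j}a_{ij}e_i\in\Bx(1,H_j)
\]
cut out $L$. The number of such tuples is
\[
\prod_{i<j}\frac{H_j}{H_i}\ \ge\ \frac{B_0}{H_1^k}\cdot\frac{H_k}{H_2}.
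\]
Let $q$ be the probability that independent random forms $l_i\in\Bx(1,H_i)$ cut out an exceptional space. There are $O(B_0^{r+1})$ tuples in all, so the number of exceptional $L$ with the given sequence is
\[
\ll B_0^r\,Q,\qquad\text{where }Q=q\,H_1^k\,\frac{H_2}{H_k}.
\]
If $B_0\le B^{1/2}$, this is $O(B^{(r+1)/2})=O(B^{r-1})$, since $Q\le B_0$ and $r\ge3$. So we may assume $H_k\ge B^{1/(2k)}$, and it suffices to bound $Q$ by a negative power of $B$. Put $\tau=\theta/(2k(r+1))$.

\emph{Case 1: $H_1\le B^{1/(4k^2)}$.} If the $l_i$ cut out an admissible space, then $X\cap V(l_1)$ has dimension at most $k-2$. Indeed, when $\dim X=k-1$ the form $l_1$ does not vanish on $X$, and $X$ is irreducible over $\QQ$. So some $l_i$ with $i\ge2$ vanishes on a component of $X\cap V(l_1,\dots,l_{i-1})$. Given the earlier forms, this has probability $O(1/H_i)$. Thus $q\ll1/H_2$, and
\[
Q\ll H_1^k/H_k\le B^{-1/(4k)} .
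\]

\emph{Case 2: $H_k/H_1\le B^\tau$.} The product of our boxes occupies a proportion $\gg B^{-\tau k(r+1)}=T^{-1/2}$ of $\Bx(1,H_k)^k$. Since $T\le H_k$, Proposition \ref{tail} gives $q\ll T^{1/2}H_k^{-k+\eps}/T$. Hence $Q\ll B^\eps T^{-1/2}$.

\emph{Case 3: $H_1>B^{1/(4k^2)}$ and $H_k/H_1>B^\tau$.} By Proposition \ref{linear} with $H=H_1$, the forms have more than one zero on $X$ with probability $O(H_1^{-k-1})$. If they have exactly one, it is rational, and it reduces to a point of $X_p(\FF_p)$ for every $p$. Put $R=\min(H_2^k,H_1^{k+1})$. By Lemma \ref{poisson} and H\"older's inequality,
\[
q\ll H_1^{-k-1}+\prod_{i=1}^kM_i^{1/k},\qquad M_i=\Avg_{p\sim R}\sum_{P\in X_p(\FF_p)}\sigma_{H_i}(P)^k .
\]
Since $X$ contains no rational $(k-1)$-plane, only the types $c\le k-1$ occur. We have $H_1^k\le R\le H_1^{k+1}$, and $R\le H_i^k$ for $i\ge2$. So Proposition \ref{types} gives
\[
M_1\ll\frac{\log R}R\Bigl(\frac R{H_1^k}\Bigr)^{k-1},\qquad M_i\ll\frac{\log R}R\quad(i\ge2).
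\]
Therefore $q\ll H_1^{-k-1}+R^{-1/k}H_1^{1-k}\log B$. As $R^{-1/k}=\max(H_2^{-1},H_1^{-1-1/k})$, we get
\[
Q\ll\Bigl(\frac{H_1}{H_k}+H_1^{-1/k}\Bigr)\log B\le\bigl(B^{-\tau}+B^{-1/(4k^3)}\bigr)\log B .\qedhere
\]
\end{proof}

\end{document}
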